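\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cB}{\mathcal B}
\newcommand{\bB}{\overline{\mathcal B}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\Gr}{\mathrm{Gr}}
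\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathcal{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}

\title[A Verlinde formula for Hermitian symmetric spaces]{A Verlinde formula for maximal isotropic subbundles and for Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Witten's theorem relates the quantum cohomology of a Grassmannian to a Verlinde algebra. We extend it to every irreducible compact Hermitian symmetric space $X$. The isotropy representation of $X$ defines a conformal embedding, and hence a fusion category. We show that the simple objects of this category are the points of the spectrum of $\QH(X)/(\pt-1)$, and that the Schubert classes are the characters of its fusion ring. Consequently every fixed-curve Gromov--Witten invariant of $X$, in every genus, is given by a Verlinde formula and is a normalized squared norm of generalized theta functions. For orthogonal Grassmannians this provides the orthogonal Verlinde number sought by Cheong, Choe and Hitching in their enumeration of maximal isotropic subbundles.
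\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g\ge2$. If a general stable bundle on $C$ has finitely many maximal subbundles of a given rank, then by Holla \cite{Ho} their number is a Gromov--Witten invariant of a Grassmannian. Up to an elementary factor it is also a Verlinde number. This reflects Witten's identification of the quantum cohomology of the Grassmannian with a Verlinde algebra \cite{Wi}, \cite{Ag}, \cite{MO2}, and it underlies the proofs of strange duality by Belkale \cite{Be} and by Marian and Oprea \cite{MO1}.

Cheong, Choe and Hitching extended Holla's theorem to symplectic bundles \cite{CCH1} and to orthogonal bundles \cite{CCH2}. In most cases they express the number $N(g,2n,\ell,e_0)$ of maximal isotropic subbundles as a Gromov--Witten invariant of the orthogonal Grassmannian. In \cite[\S\,1]{CCH2} they propose to find an ``orthogonal Verlinde number'' which would complete the analogy. The obvious candidates fail. Already in rank $8$, the counts are not the genus $g$ Verlinde numbers of any simply connected group at any level, even up to a factor exponential in $g$ (Remark~\ref{nogo}).

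In this paper we solve the problem for all irreducible compact Hermitian symmetric spaces $X=G/P$. Let $m=\dim X$, let $h$ be the Fano index, and let $K$ be the derived group of a Levi subgroup of $P$. The isotropy representation $K\to\SL_m$ is a conformal embedding at level one. It therefore determines a fusion category $\cF$, in general not braided, which is often called a quantum subgroup. The basis $\{\sigma_\xi\}=\{q^d\sigma_w\}$ of $\QH(X)[q^{-1}]$ also labels the summands $V_\xi$ of the level one modules of $\widehat{\mathfrak{sl}}_m$, and each $V_\xi$ gives a character $\chi_\xi$ of the fusion ring of $\cF$. Let $\delta$ be the Perron--Frobenius character of $\QH(X)$ at $q=1$.

Our main results are Theorems \ref{main1} and \ref{main2}. The first says that
\[
 \sigma_\xi\ \longmapsto\ \Big(\delta(\sigma_\xi)\,\frac{\chi_\xi(M)}{\dim M}\Big)_{M\in\Irr\cF}
\]
is a ring isomorphism from $\QH(X)/(\pt-1)$ onto the functions on the simple objects of $\cF$. The second computes the Gromov--Witten invariants of a fixed curve of genus $g$. Whenever the dimension condition holds,
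\begin{equation}\label{intro}
\begin{split}
 \langle\sigma_{\xi_1},\dots,\sigma_{\xi_s}\rangle_g
 &=\Big(\frac hm\Big)^g\sum_{M\in\Irr\cF}\Big(\frac{\dim\cF}{(\dim M)^2}\Big)^{g-1}
   \prod_{i=1}^s\delta(\sigma_{\xi_i})\frac{\chi_{\xi_i}(M)}{\dim M}\\
 &=\Big(\frac hm\Big)^g\,\frac{\|\Theta_g(\xi_1,\dots,\xi_s)\|^2}{\prod_i\delta(\sigma_{\xi_i}^\vee)} .
\end{split}
\end{equation}
Here $\Theta_g$ is the map from conformal blocks of $\SL_m$ to conformal blocks of $K$, and the norm is the Hilbert--Schmidt norm for the Hermitian forms of the associated TQFTs. For orthogonal bundles of rank $2n\ge6$ with values in a line bundle of degree $\ell\equiv g-1\bmod2$, we obtain (Corollary \ref{count})
\[
 N(g,2n,\ell,e_0)\ =\ c_\ell\Big(\frac4n\Big)^g\sum_{M\in\Irr\cF}\Big(\frac{\dim\cF}{(\dim M)^2}\Big)^{g-1}
 \ =\ c_\ell\Big(\frac4n\Big)^g\|\Theta_g\|^2 ,
\]
where $c_\ell=2$ for even $\ell$ and $c_\ell=1$ for odd $\ell$. In geometric terms, $\Theta_g$ is here the pull-back $H^0(\SU_C(\binom n2),\cL)\to H^0(\SU_C(n),\cL^{n-2})$ along $E\mapsto\wedge^2E$.

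We now describe the proof. Its main step is an integrality theorem (Theorem \ref{integral}). Each character of $\QH(X)$, divided by $\delta$, is proportional to a virtual character of the Levi subgroup, and this virtual character has norm one for a natural Hermitian form. We construct it as a coordinate of an eigenvector of Steinberg's cross-section over $\Z$. Virtual characters of the Levi subgroup give classes in the Grothendieck group of $\cF$, and a class of norm one is a simple object up to sign. Counting shows that all simple objects arise in this way.

Both sides of \eqref{intro} have been studied separately. Semisimplicity and Vafa--Intriligator formulas for $X$ are known \cite{Ch}, \cite{CMP2}. We use the relation between quantum cohomology and Kostant's cyclic element found in \cite{GP} and \cite{GM}. Our Hermitian form is a specialization of the equivariant Euler form of the kind introduced by Polishchuk \cite{Po}, who also exploited the scarcity of unit vectors. For the categories $\cF$ see \cite{Xu}, \cite{KO}, \cite{EK}, and for their role in two-dimensional gauge theory see \cite{DGY}. The duality between a fusion ring and an algebra of squared operator product coefficients goes back to Pasquier and to Petkova and Zuber \cite{PZ}. It has a categorical form \cite{BJ}, and Proposition \ref{norm0} is a version of it. Dual rings of perturbed chiral rings were considered in \cite{DLZ}. Our contribution is the identification of the two sides. For $g=0$ it may be seen as a quantum form of Kostant's description \cite{Ko2} of the Schubert classes of $X$ by the summands of the exterior algebra of the tangent space.

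In \S\,2 we collect what we need about $\QH(X)$. The integrality theorem is proved in \S\,3. In \S\,4 we describe $\cF$ and compute norms of conformal blocks. The main theorems are proved in \S\,5 and applied to orthogonal bundles in \S\,6.

\subsection*{Conventions and notation}
Cohomology has complex coefficients. The representation ring of a reductive group $L$ is $R(L)$. In a unitary fusion category $\cF$, we write $\Irr\cF$ for the set of simple objects, $\dim M$ for the quantum dimension, and $\dim\cF=\sum_{M\in\Irr\cF}(\dim M)^2$. Morphisms have the norm $\|f\|^2=\operatorname{tr}(f^\dagger f)$.

\section{Quantum cohomology of Hermitian symmetric spaces}

\subsection{Notation}
Let $G$ be simple and simply connected, with maximal torus $T$, Borel subgroup $B$, Weyl group $W$, simple roots $\alpha_1,\dots,\alpha_r$, highest root $\theta$ and Weyl vector $\rho$. Identify $\mathfrak t$ with $\mathfrak t^*$ by the invariant form with $(\theta,\theta)=2$. Let $Q^\vee$ be the coroot lattice and $h=(\rho,\theta)+1$ the dual Coxeter number.

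Let $\gamma$ be a simple root with coefficient one in $\theta$. It is long. Let $\omega$ be its fundamental weight and $P$ the corresponding parabolic subgroup, with Levi subgroup $L$. Put $K=[L,L]$ and $X=G/P$. The positive roots are the disjoint union of the positive roots $\Phi_L^+$ of $L$ and of $\Psi=\{\alpha\mid(\alpha,\omega)=1\}$. With $m=\dim X=|\Psi|$ we have
\begin{equation}\label{numerics}
 \sum_{\alpha\in\Psi}\alpha=h\omega,\qquad(\omega,\omega)=\frac mh,\qquad(\rho,\omega)=\frac m2 .
\end{equation}
In particular $h$ is the Fano index of $X$. We exclude the trivial case $X=\mathbb P^1$. The possibilities are listed below. Here $\OG(n)$ is one component of the variety of isotropic $n$-planes in $\C^{2n}$, and $\kappa$ is the Dynkin index of $K\to\SL(\mathfrak g/\mathfrak p)$.
\[
\begin{array}{c|c|c|c|c}
X&m&h&K&\kappa\\\hline
\Gr(k,n)&k(n-k)&n&\SL_k\times\SL_{n-k}&(n-k,k)\\
\OG(n)&n(n-1)/2&2n-2&\SL_n&n-2\\
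\LG(n)&n(n+1)/2&n+1&\SL_n&n+2\\
\text{quadric},\ m\ge5&m&m&\Spin_m&2\\
E_6/P_1&16&12&\Spin_{10}&4\\
E_7/P_7&27&18&E_6&6
\end{array}
\]

\subsection{The Schubert basis}
The ring $\QH(X)[q^{-1}]$ is graded with $\deg q=h$. It has the basis $q^d\sigma_w$, where $d\in\Z$ and $w$ runs over the set $W^P$ of minimal representatives of $W/W_L$. We relabel this basis. The group $\widehat W=W\ltimes hQ^\vee$ acts freely on the orbit of $\rho$, and $(\xi,\alpha)\notin h\Z$ for all $\xi\in\widehat W\rho$ and all roots $\alpha$. Put
\[
 \cB=\{\xi\in\widehat W\rho\ \mid\ 0<(\xi,\alpha)<h\ \text{ for }\alpha\in\Phi_L^+\},\qquad|\xi|=(\rho-\xi,\omega).
\]
Every orbit of $W_L\ltimes hQ_L^\vee$ in $\widehat W\rho$ contains exactly one $\xi\in\cB$, and exactly one element $w^{-1}\rho-dh\gamma$ with $(w,d)\in W^P\times\Z$. We set
\[
 \sigma_\xi=q^d\sigma_w,\qquad\sigma_\xi^\vee=q^{-d}\sigma_w^\vee ,
\]
where $\sigma_w^\vee$ is the Poincar\'e dual class. Then $\deg\sigma_\xi=\ell(w)+dh=|\xi|$ and $\sigma_\rho=1$. Multiplication by $q$ defines a permutation $\bq$ of $\cB$. Let $\pt$ be the class of a point.

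\begin{lemma}\label{seidel}
We have $\pt\cdot\sigma_\xi=\sigma_{\bp\xi}$, where $\bp\xi=\xi-h\omega$. If $w_0w_L$ has order $k$, where $w_0$ and $w_L$ are the longest elements of $W$ and $W_L$, then $\pt^k=q^{km/h}$.
\end{lemma}

\begin{proof}
Put $v=w_0w_L$. By \cite{CMP1}, the product $\pt\cdot\sigma_w$ is a power of $q$ times the Schubert class of the coset $vwW_L$. We have $v^{-1}\rho=\rho-h\omega$, so $(vw)^{-1}\rho\equiv w^{-1}\rho-h\omega$ modulo $hQ^\vee$. The power of $q$ is determined by the degree.
\end{proof}

Thus $\QH(X)/(\pt-1)$ has a basis indexed by the finite set $\bB=\cB/\bp$. The permutations $\bp$ and $\bq$ raise the degree by $m$ and $h$. If a function $\varphi$ on $\cB$ is invariant under both, then summing it over $0\le|\xi|<mh$ gives
\begin{equation}\label{average}
 \sum_{\xi\in\bB}\varphi(\xi)=\frac mh\sum_{\xi\in\cB/\bq}\varphi(\xi).
\end{equation}

Put $t_\xi=\exp(2\pi i\xi/h)\in T$. This is a regular element, and its $W_L$-orbit depends only on the class of $\xi$ in $\cB/\bq=W^P$. The function
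\[
 \mu(\xi)=\prod_{\alpha\in\Psi}|1-e^\alpha(t_\xi)|^{-1}
\]
is invariant under $\bp$ and $\bq$.

\begin{lemma}\label{mass}
We have $\sum_{\xi\in\cB/\bq}\mu(\xi)=1$.
\end{lemma}

\begin{proof}
For $\xi=w^{-1}\rho$ with $w\in W^P$, formula \eqref{numerics} gives
\[
 \prod_{\alpha\in\Psi}(1-e^{-\alpha}(t_\xi))=e^{-\pi i(m/2-\ell(w))}\prod_{\alpha\in\Psi}2i\sin\frac{\pi(\alpha,\xi)}h .
\]
Exactly $\ell(w)$ of the sines are negative, so the product equals $\mu(\xi)^{-1}$. The claim is now the Lefschetz formula for the trace of $t_\rho$ on $H^*(X,\mathcal O_X)=\C$.
\end{proof}

\subsection{Characters and Gromov--Witten invariants}\label{PF}
A \textsl{character} of a ring is a ring homomorphism to $\C$. The group $\C^*$ acts on the characters of $\QH(X)[q^{-1}]$ by $(z\cdot x)(\sigma_\xi)=z^{|\xi|}x(\sigma_\xi)$.

Let $H$ be the hyperplane class. By Cheong and Li \cite{CL}, multiplication by $H$ on $\QH(X)_{q=1}$ has a nonnegative irreducible matrix in the Schubert basis. Its eigenvalues of maximal modulus are simple, and differ from the spectral radius by $h$-th roots of unity. The left Perron--Frobenius eigenvector is therefore a multiple of a character $\delta$. This is the only character with $\delta(q)=1$ and $\delta(\sigma_\xi)>0$ for all $\xi$. Moreover, a character $x$ with $x(q)=1$ and $|x(H)|$ maximal is of the form $z\cdot\delta$ with $z^h=1$. Lemma \ref{seidel} gives $\delta(\pt)=1$. For any character $x$ we define a function on $\cB$ by
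\[
 f_x(\xi)=x(\sigma_\xi)/\delta(\sigma_\xi).
\]

Let $\cE=\sum_{w\in W^P}\sigma_w\sigma_w^\vee$ be the quantum Euler class. If $\sum_i|\xi_i|=m(1-g)$, we put
\[
 \langle\sigma_{\xi_1},\dots,\sigma_{\xi_s}\rangle_g=\text{the coefficient of $\pt$ in }\sigma_{\xi_1}\cdots\sigma_{\xi_s}\cE^g .
\]
For $\sigma_{\xi_i}=q^{d_i}\sigma_{w_i}$, this is the Gromov--Witten invariant $\langle\sigma_{w_1},\dots,\sigma_{w_s}\rangle_{g,d}$ of a fixed curve of genus $g$ in degree $d=-\sum d_i$; see \cite{CMP2}, \cite{BuP}.

\section{An integrality theorem}

\begin{theorem}\label{integral}
The algebra $\QH(X)_{q=1}$ is semisimple. For each of its characters $x$ there exists $a\in R(L)$ such that $f_x$ is a constant multiple of $\xi\mapsto a(t_\xi)$ and
\[
 \sum_{\xi\in\cB/\bq}\mu(\xi)\,|a(t_\xi)|^2=1 .
\]
\end{theorem}

We prove this uniformly for simply laced $G$, and then treat the two remaining families.

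\subsection{Eigenvectors on the Steinberg section}
Assume that $G$ is simply laced, and regard it as a Chevalley group over $\Z$, with root subgroups $x_\alpha$ and standard lifts $\dot s_i$ of the simple reflections. Let $U$ be the representation of highest weight $\omega$, which is minuscule. Its integral form $U_\Z$ has a weight basis $u_\lambda$, $\lambda\in W\omega$, which the $\dot s_i$ permute up to sign. Let $u_\lambda^*$ be the dual basis, and $\lambda_-$ the lowest weight. Consider
\[
 \Sigma=\{x_{\alpha_1}(z_1)\dot s_1\cdots x_{\alpha_r}(z_r)\dot s_r\}\ \cong\ \mathbb A^r_\Z .
\]
By Steinberg \cite[Theorems 1.4 and 7.9]{St}, over any algebraically closed field $\Sigma$ is a cross-section of the regular conjugacy classes, and the fundamental characters map it isomorphically to $\mathbb A^r$. Hence they do so over $\Z$. We obtain a $W$-invariant morphism $s\colon T\to\Sigma$ over $\Z$ such that $s(t)$ and $t$ have the same fundamental characters.

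\begin{proposition}\label{eigen}
There exist $a=\sum_\lambda a_\lambda u_\lambda\in R(L)\otimes U_\Z$ and $a^*\in R(L)\otimes U_\Z^*$ with the following properties.
\begin{enumerate}
\item[(a)] $a_{\lambda_-}=1$ and $a^*(u_\omega)=1$.
\item[(b)] If $t\in T(\C)$ is regular and $s(t)=ktk^{-1}$, then $a(t)\in\C\,ku_\omega$ and $a^*(t)\in\C\,ku_\omega^*$.
\item[(c)] $a^*(a)=\pm e^\nu\prod_{\alpha\in\Psi}(1-e^{-\alpha})$ for some weight $\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $G/P$ as a closed subscheme of $\mathbb P(U_\Z)$. We claim that, over any algebraically closed field, a point $y\in G/P$ fixed by an element of $\Sigma$ has nonzero $u_{\lambda_-}$-coordinate. Suppose that $y\in B[u_\lambda]$. An element of $B\dot s_iB$ maps a cell $B[u_{\lambda'}]$ into $B[u_{s_i\lambda'}]\cup B[u_{\lambda'}]$, and into the first of these if $(\lambda',\alpha_i)>0$. Apply the $r$ factors of our element to $y$ in turn. The $i$-th factor changes the label of the cell by a multiple of $\alpha_i$, and the total change is zero. So each change is zero, and $(\lambda,\alpha_i)\le0$ for all $i$. Thus $\lambda=\lambda_-$, which proves the claim.

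Over the function field $\Q(T)$, the element $s(t)$ has the simple eigenvalue $e^\omega$ on $U$. The eigenline lies on $G/P$, since $s(t)$ is conjugate to $t$ over the algebraic closure. Let $\Gamma\subset T_\Z\times G/P$ be the closure of this point. By the claim, $\Gamma$ lies in an affine chart over $T_\Z$. It is thus finite and birational over the normal scheme $T_\Z$, so it is a section. Hence the eigenvector $a$ normalized by $a_{\lambda_-}=1$ has coordinates in $\Z[T]$. By uniqueness they are $W_L$-invariant, so they lie in $R(L)$. The same argument for $U^*$, whose lowest weight vector is $u_\omega^*$, gives $a^*$ with $a^*\circ s(t)=e^\omega a^*$ and $a^*(u_\omega)=1$.

Over $\C$, the conjugation map from $G\times\Sigma$ onto the set of regular elements is smooth. So if $b(t)$ is a holomorphic family of regular elements with the same fundamental characters as $t$, then locally $s(t)=k(t)b(t)k(t)^{-1}$ with $k(t)$ holomorphic, and we may prescribe the conjugating element at one point. Taking $b(t)=t$, we get (b) for general $t$, and then for all regular $t$ by continuity.

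By (b), the function $D=a^*(a)$ does not vanish at regular points. Let $\alpha$ be a positive root. Near a general point of a component of $\{e^\alpha=1\}$ we may take $b(t)=t\,x_\alpha(1)$. For the eigenvalue $e^\omega$, this element has the eigenvector $u_\omega$ and the left eigenvector
\[
 u_\omega^*\quad\text{if }\alpha\notin\Psi,\qquad\qquad(1-e^{-\alpha})u_\omega^*\pm u_{\omega-\alpha}^*\quad\text{if }\alpha\in\Psi .
\]
These vectors vanish nowhere, and by (a) neither do $a$ and $a^*$. So their translates by $k(t)$ agree with $a$ and $a^*$ up to units. It follows that $D$ and $\prod_{\alpha\in\Psi}(1-e^{-\alpha})$ have the same divisor on $T_\C$. By Gauss's lemma their ratio is $je^\nu$ with $j\in\Z$. Finally, $e^\omega$ is a simple eigenvalue of $s(t)$ at the generic point of $T$ in every characteristic $p$, and $a$, $a^*$ are nonzero right and left eigenvectors there. Hence $D\not\equiv0\bmod p$, and $j=\pm1$.
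\end{proof}

\subsection{The simply laced case}
We prove Theorem \ref{integral} in four steps.

\smallskip\noindent\textit{Step 1: the idempotents.}
By \cite[Theorem 1]{GM}, we may identify $\QH(X)_{q=1}$ with $U$ so that $\sigma_w$ has weight $w\omega$ and $H$ acts as a cyclic element
\[
 \Xi=X_{-\alpha_1}+\dots+X_{-\alpha_r}+X_\theta ,
\]
a sum of nonzero root vectors. By Kostant \cite{Ko1}, $\Xi$ is regular semisimple. Let $T'$ be the maximal torus centralizing it. By the equivariant Chevalley formula \cite{Mi}, equivariant quantum multiplication by $H$ at the parameter $y\in\mathfrak t$ is $\Xi-y+\omega(y)$. For general $y$ it has distinct eigenvalues. All the equivariant multiplication operators are then diagonal in its eigenbasis, so they commute with the centralizer of $\Xi-y$ in $\mathfrak g$. Centralizers of regular elements vary continuously. Letting $y\to0$, we find that $\QH(X)_{q=1}$ preserves the weight spaces of $T'$, which are lines. So the algebra is semisimple, and these lines are spanned by its primitive idempotents $\epsilon_x$.

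\smallskip\noindent\textit{Step 2: exchanging the two tori.}
Number the simple roots so that the Coxeter element $c=s_1\cdots s_r$ is bipartite, and put $\dot c=\dot s_1\cdots\dot s_r\in\Sigma$. Since $\Ad(t_\rho)\Xi=e^{-2\pi i/h}\Xi$, the element $t_\rho$ normalizes $T'$ and induces a Coxeter element on it \cite{Ko1}. All Coxeter elements are conjugate, and so are all lifts of $c$, because $1-c$ is surjective on $T$. Hence there is a $k\in G$ with
\[
 kT'k^{-1}=T,\qquad kt_\rho k^{-1}=\dot c .
\]
Write $k\epsilon_x=\nu_xu_{\lambda(x)}$ with $\nu_x\in\C^*$, and let $x_1$ be the character with $\lambda(x_1)=\lambda_-$. For $\xi=w^{-1}\rho$ we have $s(t_\xi)=\dot c=(k\dot w)t_\xi(k\dot w)^{-1}$. By Proposition \ref{eigen}(b), the vector $a(t_\xi)$ is proportional to $k\sigma_w=\sum_xx(\sigma_w)\nu_xu_{\lambda(x)}$. Therefore
\begin{equation}\label{ratio}
 a_{\lambda(x)}(t_\xi)=\frac{\nu_x}{\nu_{x_1}}\cdot\frac{x(\sigma_\xi)}{x_1(\sigma_\xi)} .
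\end{equation}

\smallskip\noindent\textit{Step 3: the norms.}
The Hermitian form with orthonormal basis $u_\lambda$ is invariant under a compact form of $G$ containing $\dot c$. The lines $\C k\sigma_w$ are the weight spaces of the torus centralizing $\dot c$, so they are orthogonal. Choose a unit vector $\sum_\lambda n_{w\lambda}u_\lambda$ in each. The matrix $(n_{w\lambda})$ is unitary. By Proposition \ref{eigen}(b), the orthogonal projection onto $\C k\sigma_w$ is the value of $a\otimes a^*/a^*(a)$ at $t_\xi$, where $\xi=w^{-1}\rho$. Take the $u_{\lambda_-}$-coordinate of the projection of $u_\omega$. By (a) and (c) we obtain
\[
 |n_{w\lambda_-}|\,|n_{w\omega}|=\mu(\xi).
\]
By Lemma \ref{mass} these numbers add up to $1$. Thus equality holds in the Cauchy--Schwarz inequality for the unit vectors $(|n_{w\lambda_-}|)_w$ and $(|n_{w\omega}|)_w$, and so $|n_{w\lambda_-}|^2=\mu(\xi)$. As $a_\lambda(t_\xi)=n_{w\lambda}/n_{w\lambda_-}$, we conclude that
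\[
 \sum_{\xi\in\cB/\bq}\mu(\xi)|a_\lambda(t_\xi)|^2=\sum_w|n_{w\lambda}|^2=1\qquad\text{for every }\lambda .
\]

\smallskip\noindent\textit{Step 4: the character $x_1$.}
We have $x(H)=\lambda(x)(\Ad(k)\Xi)$, and $\Ad(k)\Xi\in\mathfrak t$ is an eigenvector of $c$ for $e^{-2\pi i/h}$. As $h\ge3$, it is an isotropic vector of the complexified Coxeter plane $\Pi$. So $|x(H)|$ is a fixed multiple of the length of the orthogonal projection of $\lambda(x)$ to $\Pi$. A dihedral subgroup of $W$ acts on $\Pi$ with a fundamental domain in the closed antidominant chamber \cite[\S\,3.17]{Hu}. Hence some $\lambda\in W\omega$ has a projection $p$ which is of maximal length and antidominant. Then $(\lambda_-,p)\ge(\lambda,p)=(p,p)$, so the projection of $\lambda_-$ has maximal length too. By \S\,\ref{PF}, $x_1=z\cdot\delta$ with $z=e^{-2\pi ij/h}$ for some $j\in\Z$.

The function $z^{|\xi|}$ is a constant multiple of $e^{j\omega}(t_\xi)$. By \eqref{ratio} and Step 3, the element $e^{j\omega}a_{\lambda(x)}\in R(L)$ has the required properties.\qed

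\subsection{Odd quadrics and Lagrangian Grassmannians}
Let $X$ be the quadric of dimension $m=h=2n-1$. Then $\QH(X)_{q=1}=\C[H]/(H^{m+1}-4H)$, which is semisimple. The Schubert classes of degree $j<m$ are positive multiples of $H^j$, and $\pt=\frac12H^m-1$; see \cite{CMP2}. For the $m$ characters $z\cdot\delta$ with $z^h=1$, take $a=e^{j\omega}$ and use Lemma \ref{mass}. For the remaining character, $f_x$ is $1$ at $\rho$, is $-1$ at $\bp\rho$, and is zero on the rest of $\cB/\bq$. In the usual coordinates $\omega=\varepsilon_1$ and $\rho=(\frac h2,\frac h2-1,\dots,\frac12)$. Take
\[
 a=e^{\varepsilon_1/2}\prod_{i\ge2}(e^{\varepsilon_i/2}+e^{-\varepsilon_i/2}).
\]
The function $a(t_\xi)$ changes sign under $\bp$. It vanishes at the other points $w^{-1}\rho$, whose second coordinate is $h/2$. Since $e^{\varepsilon_1}(t_\rho)=-1$, we have
\[
 \mu(\rho)^{-1}=2\prod_{i\ge2}|1+e^{\varepsilon_i}(t_\rho)|^2=2|a(t_\rho)|^2 .
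\]
So $a$ has norm one.

Now let $X=\LG(n)$. We compare it with $X'=\OG(n+2)$, for which the theorem is proved; primes refer to $X'$. By Kresch and Tamvakis \cite[Theorem 1]{KT1}, \cite[Theorem 1]{KT2}, both quantum cohomology rings are the ring of symmetric polynomials in $n+1$ variables modulo $\widetilde Q_{i,i}$, $1\le i\le n$. Here $q=2e_{n+1}$ and $q'=e_{n+1}^2/4$. Regard strict partitions as sets. The Schubert classes of $X$ are the $\widetilde Q_\lambda$ for $\lambda\subset\{1,\dots,n\}$. Those of $X'$ are positive multiples of $\widetilde Q_\lambda$ and of $\widetilde Q_{\lambda\cup\{n+1\}}=e_{n+1}\widetilde Q_\lambda$. Rescaling the grading by a positive number therefore identifies $\QH(X)_{q=1}$ with the factor $e_{n+1}=2$ of $\QH(X')_{q'=1}$. It takes $\delta$ to $\delta'$, and $x$ to a character $x'$ with
\[
 f_{x'}(\lambda)=f_{x'}(\lambda\cup\{n+1\})=f_x(\lambda).
\]

Put $\zeta=e^{\pi i/(n+1)}$. The element $t_\lambda\in L=\GL_n$ has the eigenvalues $z_j=\zeta^{\pm j}$, $1\le j\le n$, with the minus sign for $j\in\lambda$. The images in $\GL_{n+2}$ of $t'_\lambda$ and $t'_{\lambda\cup\{n+1\}}$ both have the eigenvalues $z_1,\dots,z_n,1,-1$. Hence at both points
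\[
 (\mu')^{-1}=2\prod_{i\le j}|1-z_iz_j|=2\mu(\lambda)^{-1}.
\]
We have $R(L')=R(\GL_{n+2})\oplus e^{\omega'}R(\GL_{n+2})$, and $e^{\omega'}$ takes opposite values at the two points. So the element $a'$ attached to $x'$ can be replaced by its component in $R(\GL_{n+2})$ without changing its values. Then $a=a'(z_1,\dots,z_n,1,-1)\in R(\GL_n)$ is as required. This completes the proof of Theorem \ref{integral}.\qed

\section{The fusion category and its conformal blocks}

\subsection{The conformal embedding}
The Killing form of $\mathfrak g$ restricts on $\mathfrak k$ to the Killing form of $\mathfrak k$ plus twice the trace form of $\mathfrak g/\mathfrak p$. Hence the level $\kappa$, shifted by the dual Coxeter numbers of $\mathfrak k$, is the form $h(\ ,\ )$. Let $\cC$ be the modular category of integrable $\widehat{\mathfrak k}$-modules of level $\kappa$. For $\xi\in\cB$, let $\xi_K$ be the projection of $\xi$ to $\omega^\perp$, and let $V_\xi\in\Irr\cC$ have highest weight $\xi_K-\rho_K$. The product of $|\sin(\pi(\alpha,\xi)/h)|$ over all positive roots of $G$ is $\widehat W$-invariant, so
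\begin{equation}\label{qdim}
 d_\xi:=\dim V_\xi=\prod_{\alpha\in\Phi_L^+}\frac{\sin(\pi(\alpha,\xi)/h)}{\sin(\pi(\alpha,\rho)/h)}=\frac{\mu(\xi)}{\mu(\rho)} .
\end{equation}

Let $\cD$ be the category of integrable level one modules of $\widehat{\mathfrak{sl}}(\mathfrak g/\mathfrak p)$. Its simple objects $F_j$, $j\in\Z/m$, are invertible, and $F_j$ has top component $\wedge^j(\mathfrak g/\mathfrak p)$ for $0\le j<m$. The embedding $\mathfrak k\subset\mathfrak{sl}_m$ is conformal, with the known branching rule
\begin{equation}\label{branch}
 F_j\cong\bigoplus_{\xi\in\cB,\ |\xi|=j}V_\xi\qquad(j\in\Z);
\end{equation}
see \cite[\S\,5]{CKMP}. To fix conventions we recall why this holds. The quotient of the Weyl--Kac denominator identities for $\widehat{\mathfrak g}$ and $\widehat{\mathfrak l}$ expresses
\[
 \prod_{\alpha\in\Psi}\prod_{k\ge0}(1-e^{-\alpha}y^k)(1-e^\alpha y^{k+1})
\]
as a signed sum of the irreducible $\widehat{\mathfrak l}$-characters of highest weights $\xi-\rho$, $\xi\in\cB$. This product is the supercharacter of the fermionic Fock space of $\mathfrak g/\mathfrak p$. The part of charge $j$ has parity $j$, and is the tensor product of $F_j$ with a Heisenberg module. Comparing charges gives \eqref{branch}. The summands in \eqref{branch} are pairwise nonisomorphic, since $\xi_K$ and $|\xi|$ determine $\xi$.

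We use the following general facts about conformal embeddings.
\begin{enumerate}
\item[(i)] The category $\cC$ is unitary, and $A=F_0$ is a connected commutative Q-system in it. Its modules form a unitary fusion category
\[
 \cF:=\cC_A ,
\]
in which the local modules form the subcategory $\cD$ (\cite{KO}, \cite{HKL}, \cite{Gui}).
\item[(ii)] The functor $V\mapsto A\otimes V$ is a unitary tensor functor $\cC\to\cF$. Up to a constant factor, the isomorphism $\Hom_\cC(V,M)\cong\Hom_\cF(A\otimes V,M)$ is an isometry.
\item[(iii)] The Drinfeld center $\cZ(\cF)$ is $\cC\boxtimes\cD^{\mathrm{rev}}$, and the forgetful functor takes $V\boxtimes F_j$ to $(A\otimes V)\otimes_AF_j$ \cite[Corollary 3.30]{DMNO}.
\end{enumerate}

\subsection{Characters of the fusion ring}
By \eqref{branch}, (ii) and (iii), the simple objects $Z$ of $\cZ(\cF)$ with $\Hom_\cF(\one,Z)\ne0$ are the distinct objects
\[
 Z_\xi=V_\xi\boxtimes F_{-|\xi|},\qquad\xi\in\bB ,
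\]
and for each of them this space is a line.

Let $Z\in\cZ(\cF)$ have half-braiding $\beta_M\colon M\otimes Z\to Z\otimes M$. For $v\in\Hom_\cF(\one,Z)$, let $\Lambda_Mv\in\Hom_\cF(\one,Z)$ be the partial trace over $M$ of $\beta_M\circ(1\otimes v)$. The hexagon axiom gives $\Lambda_{M\otimes M'}=\Lambda_M\Lambda_{M'}$. For $Z=Z_\xi$ the operator $\Lambda_M$ is a scalar, which we denote by $\chi_\xi(M)$. Thus $\chi_\xi$ is a character of the Grothendieck ring $K_0(\cF)$, and $\chi_\rho=\dim$. If $M$ comes from $\cZ(\cF)$, then $\chi_\xi(M)$ is the usual ratio of $S$-matrix entries of $\cZ(\cF)$.

\begin{lemma}\label{chars}
\begin{enumerate}
\item[(a)] The matrix $\big((d_\xi/\dim\cF)^{1/2}\chi_\xi(M)\big)$, with $\xi\in\bB$ and $M\in\Irr\cF$, is square and unitary.
\item[(b)] For $b\in R(K)$ and $j\in\Z$ there is a class $y\in K_0(\cF)$ such that
\[
 \chi_\xi(y)=b\big(\exp(2\pi i\xi_K/h)\big)\,e^{2\pi ij|\xi|/m}\qquad\text{for all }\xi .
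\]
\item[(c)] $\dim\cF=m/(h\mu(\rho))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \cite[Theorem 2.13]{Os}. It states that restriction to $K_0(\cZ(\cF))$ and the $S$-matrix give a bijection from the irreducible representations of $K_0(\cF)$ to the simple $Z$ with $\Hom_\cF(\one,Z)\ne0$. The representation attached to $Z$ has the dimension of this space, and its formal codegree is $\dim\cF/\dim Z$. In our case, the $\chi_\xi$ are therefore all the irreducible representations, and $\sum_M|\chi_\xi(M)|^2=\dim\cF/d_\xi$. Distinct characters of a fusion ring are orthogonal, so (a) follows.

By the Kac--Peterson formula \cite[Chapter 13]{Kac}, if $V\in\Irr\cC$ has top component with character $b$, then $\chi_\xi(A\otimes V)=b(\exp(\pm2\pi i\xi_K/h))$. Likewise $\chi_\xi(F_j)=e^{\pm2\pi ij|\xi|/m}$. The signs depend only on conventions, and can be changed by taking duals. By Weyl's formula, any irreducible character of $K$ agrees at these points with $0$ or with $\pm b$ for such a $b$. This proves (b).

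Taking $M=\one$ in (a) gives $\dim\cF=\sum_{\bB}d_\xi$. Now (c) follows from \eqref{qdim}, \eqref{average} and Lemma \ref{mass}.
\end{proof}

\subsection{Norms of conformal blocks}\label{blocks}
Suppose that $j_1+\dots+j_s\equiv0\bmod m$. The space of level one blocks on $\mathbb P^1$ with labels $F_{j_1},\dots,F_{j_s}$ is a line. Viewed as a block for $\mathfrak k$, its generator is the morphism
\[
 \phi\colon F_{j_1}\otimes\dots\otimes F_{j_s}\longrightarrow F_{j_1}\otimes_A\dots\otimes_AF_{j_s}\cong A\longrightarrow\one
\]
of $\cC$. We normalize it by $\|\phi\|^2=(\dim_\cC A)^{s-1}$. For $|\xi_i|=j_i$, choose isometries $\iota_i\colon V_{\xi_i}\to F_{j_i}$ and put
\[
 \vartheta(\xi_1,\dots,\xi_s)=\phi\circ(\iota_1\otimes\dots\otimes\iota_s)\in\Hom_\cC(V_{\xi_1}\otimes\dots\otimes V_{\xi_s},\one).
\]
This is well defined up to a phase. The next result shows in particular that the vacuum block $\vartheta(\rho,\dots,\rho)$ has norm one.

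\begin{proposition}\label{norm0}
We have
\[
 \|\vartheta(\xi_1,\dots,\xi_s)\|^2=\sum_{M\in\Irr\cF}\frac{(\dim M)^2}{\dim\cF}\prod_{i=1}^sd_{\xi_i}\frac{\chi_{\xi_i}(M)}{\dim M}.
\]
\end{proposition}

\begin{proof}
Choose isometries $v_i\colon\one\to Z_{\xi_i}$ in $\cF$. Put $Z=\bigotimes_iZ_{\xi_i}$ and $v=\bigotimes_iv_i$. The operator
\[
 \pi=(\dim\cF)^{-1}\sum_M(\dim M)\Lambda_M
\]
is the orthogonal projection of $\Hom_\cF(\one,Z)$ onto $\Hom_{\cZ(\cF)}(\one,Z)$. Indeed, decompose $Z$ into simple objects of $\cZ(\cF)$ and apply Lemma \ref{chars}(a). We compute $\|\pi v\|^2$ in two ways.

For simple $M$, the endomorphism $(v_i^\dagger\otimes1)\beta_M(1\otimes v_i)$ of $M$ has trace $\chi_{\xi_i}(M)$, so it is the scalar $\chi_{\xi_i}(M)/\dim M$. The corresponding endomorphism for $v$ is the composition of these. Hence
\begin{equation}\label{firstway}
 \|\pi v\|^2=v^\dagger\pi v=\sum_M\frac{(\dim M)^2}{\dim\cF}\prod_i\frac{\chi_{\xi_i}(M)}{\dim M}.
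\end{equation}

Next, let $\psi$ be a unit vector of the line $\Hom_\cD(\one,\bigotimes_iF_{-j_i})$. By (iii), the map $\varphi\mapsto\varphi\boxtimes\psi$ is an isometry of $\Hom_\cC(\one,\bigotimes_iV_{\xi_i})$ onto $\Hom_{\cZ(\cF)}(\one,Z)$. Let $\tilde\iota_i\colon A\otimes V_{\xi_i}\to F_{j_i}$ be the $A$-linear extension of $\iota_i$. We have $\|\iota_i\|^2=d_{\xi_i}$. By (ii) we may therefore take for $v_i^\dagger$ the map $d_{\xi_i}^{-1/2}\,\tilde\iota_i\otimes1$, followed by a pairing $F_{j_i}\otimes_AF_{-j_i}\to A$ which depends only on $j_i$. The half-braidings of the objects $F_{-j_k}$ are natural with respect to the $\tilde\iota_i$. Thus
\[
 v^\dagger\circ(\varphi\boxtimes\psi)=c\,\prod_id_{\xi_i}^{-1/2}\cdot\vartheta(\xi_1,\dots,\xi_s)\circ\varphi ,
\]
where $c$ depends only on $j_1,\dots,j_s$. It follows that
\begin{equation}\label{secondway}
 |c|^2\,\|\vartheta(\xi_1,\dots,\xi_s)\|^2=\|\pi v\|^2\prod_id_{\xi_i}.
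\end{equation}

It remains to show that $|c|=1$. Write $\chi_\xi(F_k)=\eta^{k|\xi|}$, with $\eta$ a primitive $m$-th root of unity. Apply Lemma \ref{chars}(a) to the columns $M$ and $F_k$, and use Fourier inversion on $\Z/m$. This gives
\[
 \sum_{|\xi|=j}d_\xi\chi_\xi(M)=\begin{cases}\eta^{kj}\dim\cF/m&\text{if }M=F_k,\\0&\text{if }M\notin\cD.\end{cases}
\]
In particular $\dim_\cC A=\dim\cF/m$. Now sum \eqref{secondway} over all $\xi_i$ with $|\xi_i|=j_i$. The left side gives $|c|^2\|\phi\|^2$. By \eqref{firstway}, the right side gives $(\dim_\cC A)^{s-1}$. Hence $|c|=1$.
\end{proof}

In higher genus we describe conformal blocks by factorization. The genus $g$ Verlinde space of $\cC$ with labels $V_{\xi_i}$ is the orthogonal sum
\[
 \bigoplus_{Y_1,\dots,Y_g\in\Irr\cC}\Hom_\cC\Big(\bigotimes_iV_{\xi_i}\otimes\bigotimes_{k=1}^g(Y_k\otimes Y_k^*),\ \one\Big),
\]
where, as usual in TQFT, the squared norm on each summand is divided by $\prod_k\dim Y_k$. The analogous space for $\cD$, with labels $F_{j_i}$, has an orthonormal basis $e_{\mathbf b}$ indexed by $\mathbf b\in\{0,\dots,m-1\}^g$. For $\eta\in\cB$, let $\eta^*$ be the element of degree $-|\eta|$ with $V_{\eta^*}\cong V_\eta^*$. We embed $V_\eta\subset F_{|\eta|}$ and $V_{\eta^*}\subset F_{|\eta|}^*$ by conjugate isometries. The conformal embedding induces the map
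\[
 \Theta_g(\xi_1,\dots,\xi_s)\colon\ e_{\mathbf b}\longmapsto\sum_{|\eta_k|=b_k}\vartheta(\xi_1,\dots,\xi_s,\eta_1,\eta_1^*,\dots,\eta_g,\eta_g^*),
\]
and we take this formula as its definition. Conformal embeddings are compatible with sewing \cite{BP}, so $\Theta_g$ is the factorized form of the pull-back of generalized theta functions along $K\to\SL_m$. Its Hilbert--Schmidt norm is given by $\|\Theta_g\|^2=\sum_{\mathbf b}\|\Theta_ge_{\mathbf b}\|^2$.

\begin{corollary}\label{normg}
We have
\[
 \|\Theta_g(\xi_1,\dots,\xi_s)\|^2=\sum_{M\in\Irr\cF}\Big(\frac{\dim\cF}{(\dim M)^2}\Big)^{g-1}\prod_{i=1}^sd_{\xi_i}\frac{\chi_{\xi_i}(M)}{\dim M}.
\]
\end{corollary}

\begin{proof}
The terms of $\Theta_ge_{\mathbf b}$ lie in distinct summands. Since $Z_{\eta^*}=Z_\eta^*$, the characters $\chi_{\eta^*}$ and $\overline{\chi_\eta}$ agree on $K_0(\cZ(\cF))$, and hence are equal. Apply Proposition \ref{norm0} to each term. By Lemma \ref{chars}(a), each handle multiplies the contribution of $M$ by
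\[
 \sum_{\eta\in\bB}d_\eta\frac{|\chi_\eta(M)|^2}{(\dim M)^2}=\frac{\dim\cF}{(\dim M)^2}.\qedhere
\]
\end{proof}

\section{The Verlinde formula}

\begin{theorem}\label{main1}
Let $X$ be an irreducible compact Hermitian symmetric space of dimension $m\ge2$ and index $h$, and let $\cF$ be its fusion category. For each $M\in\Irr\cF$, the formula
\[
 x_M(\sigma_\xi)=\delta(\sigma_\xi)\frac{\chi_\xi(M)}{\dim M}
\]
defines a character of $\QH(X)/(\pt-1)$. These characters give an isomorphism of algebras
\[
 \QH(X)/(\pt-1)\ \xrightarrow{\ \sim\ }\ \C^{\Irr\cF}.
\]
Moreover,
\[
 x_M(\cE)=\frac hm\cdot\frac{\dim\cF}{(\dim M)^2}\qquad\text{and}\qquad\delta(\sigma_\xi)\,\delta(\sigma_\xi^\vee)=\dim V_\xi .
\]
\end{theorem}

\begin{proof}
Write $R=\QH(X)/(\pt-1)$. By Theorem \ref{integral} and the grading, the spectrum of $\QH(X)[q^{-1}]$ is a smooth curve made of finitely many $\C^*$-orbits. The function $\pt$ has nonzero degree, so $R$ is semisimple. It therefore has $|\bB|$ characters, and $|\bB|=|\Irr\cF|$ by Lemma \ref{chars}(a).

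Let $x$ be one of them. By Lemma \ref{seidel}, $x(q)$ is a root of unity. So $x=z\cdot x'$, where $x'(q)=1$ and $z=e^{2\pi ip_0/m}$ with $p_0$ real. Let $a\in R(L)$ be attached to $x'$ by Theorem \ref{integral}. Then $f_x(\xi)$ is proportional to $z^{|\xi|}a(t_\xi)$.

Write $a=\sum_pa^{(p)}$, where $a^{(p)}\in R(L)$ involves only weights $\lambda$ with $(\lambda,\omega)=p$. By \eqref{numerics} we have $\xi=\xi_K+\frac hm(\frac m2-|\xi|)\omega$, and so
\[
 z^{|\xi|}a^{(p)}(t_\xi)=e^{\pi ip}\,a^{(p)}\big(\exp(2\pi i\xi_K/h)\big)\,e^{2\pi i(p_0-p)|\xi|/m}.
\]
Under $\bp$ this function is multiplied by $e^{2\pi i(p_0-p)}$, whereas $f_x$ is invariant. Hence the terms with $p\notin p_0+\Z$ add up to zero. In the other terms $e^{\pi ip}=\pm e^{\pi ip_0}$. Lemma \ref{chars}(b) now gives a class $y=\sum_Mn_M[M]$, with $n_M\in\Z$, such that
\[
 \chi_\xi(y)=e^{-\pi ip_0}z^{|\xi|}a(t_\xi)\qquad\text{for all }\xi .
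\]
In particular $|a(t_\xi)|$ is invariant under both $\bp$ and $\bq$. By Lemma \ref{chars}(a),(c), together with \eqref{qdim} and \eqref{average},
\[
 \sum_Mn_M^2=\sum_{\xi\in\bB}\frac{d_\xi}{\dim\cF}|\chi_\xi(y)|^2=\sum_{\xi\in\cB/\bq}\mu(\xi)|a(t_\xi)|^2=1 .
\]
Thus $y=\pm[M]$ for a simple object $M$. As $f_x(\rho)=1$, we get $f_x(\xi)=\chi_\xi(M)/\dim M$; that is, $x=x_M$. Since $M$ determines $x$, and there are as many characters as simple objects, this is a bijection. The first two assertions follow.

Let $\varepsilon\colon R\to\C$ be the coefficient of $1$ in the basis $\bB$. By Poincar\'e duality, the $\sigma_\xi$ and $\sigma_\xi^\vee$ are dual bases for the pairing $\varepsilon(\sigma\sigma')$. Lemma \ref{chars}(a), applied to the rows $\xi$ and $\rho$, gives
\begin{equation}\label{trace}
 \varepsilon=\sum_M\frac{(\dim M)^2}{\dim\cF}\,x_M .
\end{equation}
If $\epsilon_M$ denotes the idempotent belonging to $x_M$, it follows that
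\[
 \sum_{\xi\in\bB}\sigma_\xi\otimes\sigma_\xi^\vee=\sum_M\frac{\dim\cF}{(\dim M)^2}\,\epsilon_M\otimes\epsilon_M .
\]
Multiplying the two factors and using \eqref{average} gives the formula for $x_M(\cE)$. Applying $\delta=x_\one$ to the second factor gives $\sum_\xi\delta(\sigma_\xi^\vee)\sigma_\xi=(\dim\cF)\epsilon_\one$. By Lemma \ref{chars}(a) we also have $\sum_\xi d_\xi\,\sigma_\xi/\delta(\sigma_\xi)=(\dim\cF)\epsilon_\one$. Comparing coefficients proves the last formula.
\end{proof}

\begin{theorem}\label{main2}
Let $g\ge0$, and let $\xi_1,\dots,\xi_s\in\cB$ satisfy $\sum_i|\xi_i|=m(1-g)$. Then
\[
\begin{split}
 \langle\sigma_{\xi_1},\dots,\sigma_{\xi_s}\rangle_g
 &=\Big(\frac hm\Big)^g\sum_{M\in\Irr\cF}\Big(\frac{\dim\cF}{(\dim M)^2}\Big)^{g-1}\prod_{i=1}^s\delta(\sigma_{\xi_i})\frac{\chi_{\xi_i}(M)}{\dim M}\\
 &=\Big(\frac hm\Big)^g\,\frac{\|\Theta_g(\xi_1,\dots,\xi_s)\|^2}{\prod_i\delta(\sigma_{\xi_i}^\vee)} .
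\end{split}
\]
\end{theorem}

\begin{proof}
The class $\sigma_{\xi_1}\cdots\sigma_{\xi_s}\cE^g$ is homogeneous of degree $m$, so its coefficient of $\pt$ is its image under $\varepsilon$. The first equality follows from \eqref{trace} and Theorem \ref{main1}. The second follows from Corollary \ref{normg} and the identity $d_\xi=\delta(\sigma_\xi)\delta(\sigma_\xi^\vee)$.
\end{proof}

\begin{remark}
Theorem \ref{main1} is a duality. Schubert classes correspond to characters of $K_0(\cF)$, and simple objects to characters of quantum cohomology. For $\Gr(k,n)$ the matrix relating them is, up to normalization and roots of unity, the $S$-matrix of $\SL_k$ at level $n-k$. That matrix is symmetric, which is why Witten's theorem can be stated as an isomorphism of rings with their natural bases.
\end{remark}

\section{Counting formulas for orthogonal bundles}

\subsection{The orthogonal Verlinde number}
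Let $g\ge2$ and $n\ge3$, and take $X=\OG(n)$. Then $\cF$ is the category of the embedding $\wedge^2\colon\mathfrak{sl}_n\to\mathfrak{sl}_{n(n-1)/2}$ of level $n-2$, and $h/m=4/n$.

Suppose that $e_0=-\frac12n(g-1-\ell)$ is an integer. Consider a general orthogonal bundle of rank $2n$ with values in a line bundle of degree $\ell$, satisfying the hypotheses of \cite[Theorem 2.5]{CCH2}. Its maximal isotropic subbundles of rank $n$ have degree $e_0$, and their number is $N(g,2n,\ell,e_0)$. As in \cite{CCH2}, we assume that $e_0$ is even or $n$ is odd. Define $a\in\{0,1,2,3\}$ by $a\equiv-\ell\bmod4$ if $e_0$ is even, and by $a\equiv2-\ell\bmod4$ otherwise. Then $d=n(a+g-1)/4$ is an integer, and \cite[Proposition 3.3 and Corollary 7.1]{CCH2} give
\begin{equation}\label{CCH}
 N(g,2n,\ell,e_0)=c_\ell\,\langle\pt^a\rangle_{g,d},
\end{equation}
where $c_\ell=2$ for even $\ell$ and $c_\ell=1$ for odd $\ell$.

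\begin{corollary}\label{count}
With these assumptions, let $\xi\in\cB$ be defined by $\sigma_\xi=q^{-d}$. Then
\[
\begin{split}
 N(g,2n,\ell,e_0)&=c_\ell\Big(\frac4n\Big)^g\sum_{M\in\Irr\cF}\frac{\chi_\xi(M)}{\dim M}\Big(\frac{\dim\cF}{(\dim M)^2}\Big)^{g-1}\\
 &=c_\ell\Big(\frac4n\Big)^g\|\Theta_g(\xi)\|^2 .
\end{split}
\]
If $g-1-\ell$ is even, which is automatic for odd $n$, then $\chi_\xi(M)=\dim M$ for all $M$, and the insertion $\xi$ may be omitted.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main2} to \eqref{CCH}, with the single insertion $q^{-d}\pt^a$. It has the same class in $\bB$ as $\xi$, and $\delta$ takes the value $1$ on it and on its dual. Now suppose that $g-1-\ell$ is even. By Lemma \ref{seidel}, $\pt^2=q^{n/2}$ for even $n$, and $\pt^4=q^n$ for odd $n$. The integer $a+g-1$ is even, and is divisible by $4$ if $n$ is odd. In both cases $q^d=\pt^{a+g-1}$, so $\xi=\rho$ in $\bB$.
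\end{proof}

By \cite[Proposition 7.2]{CCH2}, for even $\ell$ the corresponding count in rank $2n-1$ is half of this number. In the same way, Theorem \ref{main2} for $\LG(n)$ applies to the maximal Lagrangian subbundles counted in \cite{CCH1}, with $\mathrm{Sym}^2$ and level $n+2$ in place of $\wedge^2$ and level $n-2$.

\subsection{Results for low rank}
For $g-1-\ell$ even, the first cases are as follows. They agree with the sums over roots of unity in \cite{CCH2}.
\[
\begin{array}{c|l|l}
n&\text{dimensions of the simple objects}&N(g,2n,\ell,e_0)/c_\ell\\\hline
3&1\ (3\text{ times})&4^g\\
4&1\ (6\text{ times}),\ \sqrt3\ (\text{twice})&6\cdot12^{g-1}+2\cdot4^{g-1}\\
5&1\ (10\text{ times}),\ 1+\sqrt2\ (10\text{ times})&2^{4g-1}\big((2+\sqrt2)^{g-1}+(2-\sqrt2)^{g-1}\big)
\end{array}
\]

\begin{remark}\label{nogo}
The category $\cF$ cannot be replaced by a unitary modular category. Suppose that such a category had the Verlinde numbers $uv^g(6\cdot12^{g-1}+2\cdot4^{g-1})$ for all $g\ge2$, with constants $u,v>0$. For some $k$, its simple objects would then be $3k$ invertible objects and $k$ objects of dimension $\sqrt3$. The adjoint subcategory is the centralizer of the invertible objects \cite[\S\,8.22]{EGNO}, so it would have dimension $6k/3k=2$, and would consist of two invertible objects. But it contains $Y\otimes Y^*$ for a simple $Y$ of dimension $\sqrt3$, and each invertible object occurs in $Y\otimes Y^*$ at most once. This is a contradiction.
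\end{remark}

\end{document}
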